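\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[text={6.5in,9in},centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{$p$-closed foliations with the Painlev\'e property}
\author{Claude}
\date{Autonomous unpublished manuscript}

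\begin{abstract}
Let $L$ be an algebraic differential equation of any order over a number field, closed under $p$-th powers for almost all primes $p$. We show that if its solutions are meromorphic on a fixed disc, then $L$ becomes birationally trivial over the Picard--Vessiot field of a linear equation with vanishing $p$-curvatures. A similar statement holds if the flow of $L$ is algebroid. For these equations, the conjecture of Ekedahl, Shepherd-Barron and Taylor is therefore equivalent to the Grothendieck--Katz conjecture.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\pi\colon X\to B$ be a smooth morphism with connected fibers from an affine variety onto a smooth affine curve, defined over $\Qb\subset\C$. Let $t$ be an \'etale coordinate on $B$, and let $D$ be a vector field on $X$ with $Dt=1$. The foliation $L=\sO_XD$ is a system of differential equations of order $m=\dim X-1$ in the variable $t$. Every foliation by curves over a number field has this form on a dense open set.

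According to \cite[Conjecture F]{esbt}, the leaves of $L$ should be algebraic as soon as $L$ is closed under $p$-th powers for almost all primes $p$. For linear systems this is the Grothendieck--Katz conjecture, which is open, and is known for solvable Galois groups (\cite{andre}, \cite{bost}). On the nonlinear side, Bost \cite{bost} proved the algebraicity of leaves with the Liouville property, and Druel \cite{druel} extended this to separatrices on surfaces. Liu treated foliations of codimension one that have a compact leaf on a projective manifold \cite{liu1}, or that are transversely affine \cite{liu2}. Using non-abelian Hodge theory, Lam and Litt \cite{ll} proved the conjecture for many isomonodromy foliations, assuming only that infinitely many $p$-curvatures vanish.

These results leave open whether a $p$-closed equation can be essentially nonlinear. We show that it cannot if it has the Painlev\'e property. Set $k=\Qb(B)$ and $K=\Qb(X)$, and consider the flow
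$$T\colon K\to K[[\tau]],\qquad T(f)=\sum_{n\ge0}\frac{D^nf}{n!}\,\tau^n .$$
Thus $T(f)(x,\cdot)$ is the Taylor series of $f$ along the solution through $x$. For a coordinate disc $\Delta\subset B(\C)$, set $X_\Delta=\pi^{-1}(\Delta)$. Let $\DD\subset\C$ denote a disc centered at $0$. We consider two conditions, in which $\Delta$ and $\DD$ may be arbitrarily small.
\begin{enumerate}
\item[(P)] For some $\Delta$ and $\DD$, and for Lebesgue almost every $x\in X_\Delta$, the series $T(f)(x,\cdot)$ with $f\in\sO(X)$ extend meromorphically to $\DD$.
\item[(A)] For some $\Delta$ and $\DD$, every $T(f)$ is algebraic over the field of meromorphic functions on $X_\Delta\times\DD$.
\end{enumerate}
Condition (P) holds if $L$ has the Painlev\'e property, that is, if the only movable singularities of the solutions are poles. Condition (A) allows movable branch points, and it holds whenever $L$ has algebraic leaves.

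For a differential extension $E$ of $k$, we write $K_E=\Frac(K\otimes_kE)$.

\begin{thm}\label{main}
Suppose that $L$ is closed under $p$-th powers for almost all primes $p$.
\begin{enumerate}
\item If $L$ satisfies \textup{(P)}, then there is a linear differential system over $k$, with vanishing $p$-curvature for almost all $p$, whose Picard--Vessiot field $E$ has the following property: $K_E$ is generated over $E$ by first integrals of $D$.
\item If $L$ satisfies \textup{(A)}, then there is a linear differential system over a finite extension of $k$, with vanishing $p$-curvature for almost all $p$ and Picard--Vessiot field $E$, such that $K_E$ contains $m$ first integrals algebraically independent over $E$.
\end{enumerate}
\end{thm}

So, under (P), the general solution is a rational function of $m$ arbitrary constants (a point of an $m$-dimensional variety) and of the solutions of one linear equation. Nothing is assumed about the order of $L$ or about its singularities at infinity.

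\begin{cor}\label{cor1}
Assume the Grothendieck--Katz conjecture. Then $L$ has algebraic leaves if and only if it is closed under $p$-th powers for almost all primes $p$ and satisfies \textup{(P)} or \textup{(A)}.
\end{cor}

Linear systems satisfy (P). Hence Conjecture F for equations with the Painlev\'e property over number fields is \emph{equivalent} to the Grothendieck--Katz conjecture over number fields. We do not prove the latter. The next statement concerns foliations of any rank, and two of its three cases are unconditional.

\begin{cor}\label{cor2}
Let $V\to S$ be a smooth surjective morphism with connected fibers between smooth quasi-projective varieties over $\Qb$. Let $F\subset T_V$ be a foliation complementary to the fibers, along which all paths in $S(\C)$ lift, and let $\Gamma$ be its monodromy group. Suppose that $F$ is closed under $p$-th powers for almost all primes $p$. Then $\Gamma$ is finite and $F$ has algebraic leaves in each of the following cases.
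\begin{enumerate}
\item The Grothendieck--Katz conjecture holds.
\item The group $\Gamma$ has no non-abelian free subgroup.
\item The general fiber of $V\to S$ is not uniruled.
\end{enumerate}
\end{cor}

We control the leaves only over a disc, so the criteria of \cite{bost} and \cite{druel} do not apply to them. We use instead that the disc does not shrink when the initial condition tends to infinity. The product formula transfers this fact to the valuations of $K$ at infinity, and shows that the solutions are meromorphic on a non-archimedean open unit disc. The main difficulty is then to prove that they have finitely many poles in that disc.

\subsection{Structure of the paper}
Section 2 contains the arithmetic and Galois-theoretic facts that we need. In Section 3 we prove a finiteness statement for sequences of formal solutions. We use it in Section 4 to show that the flow is rational in the initial conditions. Theorem \ref{main} and its corollaries are deduced in Section 5.

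\section{Notation, conventions and known facts}

\subsection{Conventions}
A \emph{model} is a smooth projective variety $\Xb$ with function field $K$ that maps to the completion of $B$. A prime divisor on $\Xb$ is \emph{horizontal} if it dominates this curve.

For a derivation $\xi$ of a function field over $\Qb$, we write $\xi^p\equiv0$ if the $p$-th iterate of $\xi$ vanishes modulo almost all primes. This property passes to differential subfields, to finite extensions, and to invariant subvarieties of products. If $\xi$ generates a foliation closed under $p$-th powers for almost all $p$, and $\xi z=1$ for some function $z$, then $\xi^p\equiv0$. In particular, the hypothesis of Theorem \ref{main} says that $D^p\equiv0$.

\subsection{$A$-analytic series}
The absolute values of a number field extend the usual ones of $\Q$, and sums over places are weighted by the local degrees. For $g=\sum c_\alpha z^\alpha$, let $\|g\|_{v,\rho}$ be the supremum of the numbers $|c_\alpha|_v\rho^{|\alpha|}$ if $v$ is finite, and their sum otherwise. A family of radii $\rho_v\in(0,1]$ is \emph{admissible} if $\sum_v\log(1/\rho_v)<\infty$.

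Following the terminology of \cite{bcl}, we call a series $g$ over a number field \emph{$A$-analytic} if $\|g\|_{v,\rho_v}\le1/\rho_v$ for some admissible family. This class is stable under sums, products and substitutions. It is also stable under the implicit function theorem: at the finite places, one rescales the variables by a fixed power of $\rho_v$ and solves over the valuation ring.

The following standard estimate underlies \cite[Proposition 3.9]{bost}.

\begin{lemma}\label{flow}
Let $\xi$ be a vector field with $\xi^p\equiv0$, and $f$ a function, both regular at a smooth $\Qb$-point $o$. Then $\sum_n\xi^nf\,\tau^n/n!$, expanded in \'etale coordinates at $o$, is $A$-analytic.
\end{lemma}

\begin{proof}
The series converges near $0$ at every place, by Cauchy's theorem. At almost every finite place, the expansion of $\xi^nf$ is divisible by $p^{\lfloor n/p\rfloor}$. Since $\ord_p(n!)\le\lfloor n/p\rfloor+n/(p^2-p)$, we may take $\rho_v=p^{-1/(p^2-p)}$ at these places.
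\end{proof}

\begin{lemma}\label{liouville}
Let $S$ be a projective variety, $A$ a Cartier divisor on $S$, and $o$ a smooth point, all defined over a number field. Let $w_i\to\infty$, and let $\ell_i\in H^0(S,\sO(w_iA))$ be non-zero rational functions over this field that are regular at $o$. Suppose that their expansions at $o$ satisfy
\begin{equation}\label{height}
\sum_v\log^+\|\ell_i\|_{v,\rho_v}=O(w_i)
\end{equation}
for some admissible family. Then $w_i^{-1}\log|\ell_i|$ does not tend to $-\infty$ almost everywhere on a neighborhood of $o$ in $S(\C)$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem, $\ell_i$ has a non-zero Taylor coefficient $c_i$ of degree $O(w_i)$. The product formula and \eqref{height} give $\log|c_i|\ge-O(w_i)$. The functions $w_i^{-1}\log|\ell_i|$ are plurisubharmonic and uniformly bounded above on a fixed polydisc. Suppose that they tend to $-\infty$ almost everywhere. By the mean value inequality and Fatou's lemma, they do so uniformly on a smaller polydisc. Cauchy's inequality for $c_i$ then gives a contradiction.
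\end{proof}

\subsection{Strongly normal extensions}
Let $E$ be a differential extension of $k$, finitely generated as a field, with field of constants $\Qb$. Embed it in a universal differential field with constants $\mathcal C$. Then $E/k$ is \emph{strongly normal} if $\sigma(E)\,\mathcal C=E\,\mathcal C$ for every differential $k$-embedding $\sigma$ of $E$.

\begin{fact}[{\cite[Chapter VI]{kolchin}}]\label{kolchin}
The Galois group $G$ of a strongly normal extension is an algebraic group over $\Qb$, and the Galois correspondence holds. If $G$ is linear, then $E$ is a Picard--Vessiot field. For some finite extension $k'$ of $k$, the field $Ek'$ is the function field of $G^0_{k'}$, and its derivation is given by a connection on this trivial principal bundle.
\end{fact}

\begin{fact}[{\cite[Theorem 2.9]{bost}}]\label{solvable}
Let $G$ be an algebraic group over $\Qb$, not necessarily linear, with $G^0$ solvable. A connection on a principal $G$-bundle over a curve, defined over $\Qb$ and closed under $p$-th powers for almost all $p$, has algebraic leaves.
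\end{fact}

\begin{lemma}\label{pv}
Let $E/k$ be strongly normal with group $G$, and suppose that $D^p\equiv0$ on $E$. Then $E$ is the Picard--Vessiot field of a linear system with vanishing $p$-curvature for almost all $p$. If $G^0$ is solvable, or if the Grothendieck--Katz conjecture holds, then $E/k$ is finite.
\end{lemma}

\begin{proof}
If $G^0$ is solvable, then $E/k$ is finite by Facts \ref{kolchin} and \ref{solvable}. In general, let $G_1$ be the largest connected linear subgroup of $G$. The quotient $G^0/G_1$ is an abelian variety, so the fixed field of $G_1$ is finite over $k$ by the previous case. Thus $G$ is linear, and $E=k(Z)$ for an invertible matrix $Z$ with $DZ=AZ$ and $A$ over $k$. The $p$-curvature is $(D^pZ)Z^{-1}$ up to sign, which vanishes for almost all $p$. The remaining assertion follows.
\end{proof}

\section{Formal solutions depending on a small parameter}

Let $(\kappa,\partial)$ be a differentially closed field of characteristic zero, and extend $\partial$ to $\kappa((s))$ coefficientwise. Fix a non-principal ultrafilter on the positive integers. We say that a property holds \emph{for most $j$} if it holds on a member of the ultrafilter.

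Let $\sO$ be the ultrapower of $\kappa[[s]]$. It is a valuation ring, with maximal ideal $\fm$ and valuation $|\cdot|$ written multiplicatively. The ultrapower $\kappa^*\subset\sO$ of $\kappa$ maps isomorphically onto $\sO/\fm$. A \emph{monomial} is the class of a sequence $(s^{n_j})_j$ with $n_j\in\mathbb Z$. Monomials are killed by $\partial$, and they represent all non-zero values of $|\cdot|$.

A \emph{chart} is a Noetherian differential $\Q$-algebra $A$ together with differential homomorphisms $\psi_j\colon A\to\kappa[[s]]$, given for most $j$. These define a map $A\to\sO$. An \emph{extension} of $A$ is a chart $A'$ with a differential homomorphism $A\to A'$ that is compatible with $\psi_j$ for most $j$. We say that $y\in\sO$ is \emph{accessible} if every chart has an extension whose image in $\sO$ contains $y$. The accessible elements form a differential ring. This section is concerned with the following statement.

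\begin{prop}\label{chart}
Every element of $\sO$ that is differentially algebraic over $\Q$ is accessible.
\end{prop}

The induction in the proof adapts the differential Tschirnhaus transformation from the Newton diagram method for transseries (see \cite[Chapters 13 and 14]{adh} and \cite{pc}). We first list some accessible elements.

\begin{lemma}\label{access}
The following elements of $\sO$ are accessible:
\begin{enumerate}
\item monomials;
\item elements $u\in\kappa^*$ that are differentially algebraic over $\Q$;
\item quotients $a/b$ of accessible elements;
\item roots $w\in\fm$ of a differential polynomial $Q(W)$ with accessible coefficients, provided that the linear part of $Q$ has a unit coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a chart. For (1), adjoin a constant indeterminate to $A$.

For (2), invert the separant of a minimal equation of $u$. This places $u$ in a differential subalgebra $R\subset\kappa^*$ of finite type over $\Q$. By finite presentation, the inclusion comes from differential homomorphisms $R\to\kappa$ for most $j$. Take $A\otimes_\Q R$.

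For (3), we may assume that $a,b\in A$. The differential ideal $J$ generated by $a$ and $b$ is finitely generated as an ideal. So $A[J/b]\subset A[1/b]$ is a Noetherian differential ring. Every ideal of $\kappa[[s]]$ is stable under $\partial$. Hence $\psi_j(J)\subset\psi_j(b)\kappa[[s]]$ for most $j$, and $\psi_j$ extends to $A[J/b]$.

For (4), we may assume that $Q\in A\{W\}$. Let $I\subset A$ be the inverse image of $\fm$. It is a differential ideal containing $Q(0)$. Let $\sum p_lW^{(l)}$ be the linear part of $Q$, and let $i$ be maximal with $p_i\notin I$. We may assume that $p_i$ is invertible. Let $A'$ be the quotient of $A\{W\}$ by the differential ideal generated by $Q$, and let $J\subset A'$ be generated by $I$ and all the $W^{(l)}$. Then $A'/J=A/I$.

The differential ideal $IA'+J^2$ contains $\sum_{l\le i}p_lW^{(l)}$. It follows that $J/J^2$ is generated by $I$ and $W,\dots,W^{(i-1)}$. Thus $\operatorname{gr}_JA'$ is Noetherian, and so is the differential ring $\varprojlim A'/J^n$. Since $I$ is finitely generated, $\psi_j(I)\subset(s)$ for most $j$. Writing $w=(w_j)_j$, we may then extend $\psi_j$ to this completion by $W\mapsto w_j$.
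\end{proof}

\begin{proof}[Proof of Proposition \ref{chart}]
Let $F$ be the fraction field of the ring of accessible elements that are differentially algebraic over $\Q$. By Lemma \ref{access}, it contains the monomials, and all elements of $F\cap\sO$ are accessible. Let $y\in\sO$ satisfy $P(y)=0$ with $0\ne P\in\Q\{Y\}$, and suppose that $y\notin F$.

\step1 Write $P(y+W)=\sum_{i\ge1}P_i(W)$ with $P_i$ homogeneous of degree $i$, and let $|P_i|$ be the largest value of a coefficient of $P_i$. For a monomial $\mu$, let $d(\mu)$ be the least $i$ for which $|P_i||\mu|^i$ is maximal. Choose $z\in F$ and a monomial $\mu$ with $|\mu|=|y-z|$ so that $d=d(\mu)$ is as small as possible.

The residue $u\in\kappa^*$ of $(y-z)/\mu$ is differentially algebraic over $\Q$, so $u\in F$. Set $z_1=z+\mu u$ and $w=(y-z_1)/\mu\in\fm$. Divide $P(z_1+\mu W)$ by a monomial to obtain $G\in F\{W\}$ with $|G|=1$. The homogeneous parts $G_i$ of $G(w+W)$ are proportional to $\mu^iP_i$, with a common factor. Therefore $|G_i|\le1$ for all $i$, $|G_d|=1$, and $|G_i|<1$ for $i<d$.

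\step2 Choose a term of $G_d$ with unit coefficient and remove one of its $d$ variable factors. Let $Q$ be the partial derivative of $G$ with respect to the remaining $d-1$ factors. Then $Q(w)$ is an integer multiple of a coefficient of $G_{d-1}$, where $G_0=0$. The linear part of $Q$ at $w$, and hence at $0$, has a unit coefficient.

Every non-zero linear differential operator on $\kappa$ is surjective. Successive approximation in $\kappa[[s]]$, for most $j$, therefore gives a root $w'$ of $Q$ with
$$\gamma:=|w-w'|\le|Q(w)|\le|G_{d-1}|<1 .$$
By Lemma \ref{access} (4), $w'\in F$. So $z_2=z_1+\mu w'$ lies in $F$, and $|y-z_2|=|\mu|\gamma$. As $y\notin F$, we have $\gamma\ne0$. But
$$|G_{d-1}|\gamma^{d-1}\ge\gamma^d\ge|G_i|\gamma^i\qquad\text{for all } i\ge d .$$
Thus $z_2$ gives a smaller value of $d$ than $z$, a contradiction.
\end{proof}

\section{Hankel determinants of the flow}

Set $M=k((\tau))\subset K((\tau))$. The fields $K$ and $M$ are linearly disjoint over $k$. The goal of this section is to show that the flow is rational in the initial conditions.

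\begin{prop}\label{rational}
If $D^p\equiv0$ and \textup{(P)} holds, then $T(K)\subset KM$.
\end{prop}

For a series $g=\sum b_n\tau^n$ and integers $n\ge q\ge1$, let $\sH_g(n,q)$ be the set of determinants
$$\det(b_{n_i-l})_{1\le i\le q,\ 0\le l<q},\qquad n\le n_1,\dots,n_q\le4n .$$
Two lemmas precede the proof. The first is in the spirit of the Borel--Dwork criterion.

\begin{lemma}\label{poles}
Suppose that $D^p\equiv0$ and that \textup{(P)} holds. Let $f\in K$, let $S$ be a horizontal prime divisor on a model $\Xb$, and let $\varepsilon>0$. If $q$ is large enough and $n\ge q$, then every $H\in\sH_{T(f)}(n,q)$ has a pole of order at most $\varepsilon nq$ along $S$.
\end{lemma}

\begin{proof}
Suppose the contrary. Then there is a sequence $H_i\in\sH_{T(f)}(n,q)$, where $n\ge q\to\infty$ depend on $i$, such that the pole order $e_i$ of $H_i$ is at least $\varepsilon w_i$, with $w_i=nq$. Let $o\in S(\Qb)$ be a general point over $\Delta$, and let $(z,u)$ be \'etale coordinates at $o$ with $S=\{z=0\}$. Set $\ell_i=(z^{e_i}H_i)|_S$ and $a_n=D^nf/n!$. We will contradict Lemma \ref{liouville}.

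The polar divisor of $a_n$ is at most $n+1$ times a fixed divisor. Hence $e_i=O(w_i)$, and the poles of $\ell_i$ are bounded by $w_i$ times a fixed divisor.

Choose $c\ge1$ such that $z^cf$ and $z^{c-1}D$ are regular at $o$. On the hypersurface $z=z_0z_1$ in $\mathbb A^1\times\mathbb G_m\times\Xb$, extend $D$ by $Dz_0=0$. Then $z_0^cf$ and $z_0^cD$ are regular at $(0,1,o)$, and $(z_0^cD)^p\equiv0$. Applying Lemma \ref{flow} and setting $z_1=1$, we see that $\sum z^{c(n+1)}a_n\tau^n$ is $A$-analytic. Expanding the determinant gives $\|z^{5cw_i}H_i\|_{v,\rho_v}\le\rho_v^{-5w_i}$ for an admissible family, with an extra factor $q!$ if $v$ is archimedean. This proves \eqref{height}.

Let $r<1$ be smaller than the radius of $\DD$. For almost every $x$ near $o$, there is a polynomial $Q(\tau)$ with $Q(0)=1$ such that $Q\cdot T(f)(x,\cdot)$ is holomorphic for $|\tau|\le r$. Let $\nu=\deg Q$. By column operations, we may replace $T(f)$ with $Q\,T(f)$ in the first $q-\nu$ columns of $H_i(x)$. Therefore
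$$|H_i(x)|\le q!\,C^q\,r^{-4nq}\,C^{4n\nu},$$
where $C$ and $\nu$ depend on $x$ but not on $i$. So, almost everywhere near $o$,
$$\limsup_i\ w_i^{-1}\log|z^{e_i}H_i|\le4\log(1/r)+\varepsilon\log|z| .$$
The functions on the left are plurisubharmonic and uniformly bounded above near $o$. Average over $|z|<\eta$, apply Fatou's lemma, and let $\eta\to0$. We find that $w_i^{-1}\log|\ell_i(u)|\to-\infty$ for almost every $u$, which is impossible.
\end{proof}

The second lemma is an ultrametric form of Hadamard's criterion for meromorphy \cite{hadamard}. We write $\Lambda\langle\tau\rangle$ for the Tate algebra and $\|\cdot\|$ for the Gauss norm.

\begin{lemma}\label{hadamard}
Let $\Lambda$ be a complete discretely valued field, and let $g\in\Lambda[[\tau]]$ have positive radius of convergence. Fix $q$, and suppose that $\max\{|H|:H\in\sH_g(n,q)\}\to0$ as $n\to\infty$. Then $Qg\in\Lambda\langle\tau\rangle$ for some non-zero polynomial $Q$ of degree less than $q$.
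\end{lemma}

\begin{proof}
By the theory of elementary divisors, there are polynomials $Q_n$ of degree less than $q$ with $\|Q_n\|=1$ such that the coefficients of $Q_ng$ in degrees $n,\dots,4n$ are bounded by numbers $\theta_n\to0$. Let $P_n$ be the part of $Q_ng$ of degree at most $4n$. The polynomial $P_{2n}Q_n-P_nQ_{2n}$ is divisible by $\tau^{4n+1}$. Its coefficients therefore involve only those of $P_n$ and $P_{2n}$ in degrees greater than $4n-q$, and its norm is at most $\max(\theta_n,\theta_{2n})$.

Let $n$ run through the powers of $2$. Then $P_n/Q_n$ has a limit $G$ in the completion of $\Lambda(\tau)$. Consider the linear map $Q\mapsto QG$ modulo the closed subspace $\Lambda\langle\tau\rangle$, defined on polynomials of degree less than $q$. It sends the unit vectors $Q_n$ to a sequence tending to $0$, so it is not injective. Say $QG=N\in\Lambda\langle\tau\rangle$ with $Q\ne0$.

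Let $\rho<1$ be smaller than the radius of convergence of $g$. Both $QP_n-Q_nN$ and $Q_ng-P_n$ tend to $0$ for the Gauss norm of radius $\rho$. Hence so does $Q_n(Qg-N)$. Since $\|Q_n\|_\rho\ge\rho^q$, we obtain $Qg=N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Let $f\in K^*$ and $a_n=D^nf/n!$. Let $\Xb_k$ be the generic fiber of a model, and let $\Sigma\subset\Xb_k$ be a reduced divisor outside of which $f$, $1/f$ and $D$ are regular. In Steps 1 to 3 we fix a component $S$ of $\Sigma$.

\step1 The completion of $K$ along $S$ is a field $\kappa_0((z))$ with $k\subset\kappa_0$. For $j\ge1$, embed it in $\Lambda=\kappa_0((s))$ by $z=s^j$, and set
$$\phi_j(g)=T(g)(s\tau)\in\Lambda[[\tau]]\qquad(g\in K).$$
By Lemma \ref{poles} with $\varepsilon=1/(2j)$, there is a $q$ such that the elements of $\sH_{\phi_j(g)}(n,q)$ have order at least $nq-q^2-nq/2$ in $s$. So Lemma \ref{hadamard} applies, and $\phi_j$ is an embedding
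$$\phi_j\colon K\to\Frac\Lambda\langle\tau\rangle\subset\Lambda':=\kappa_0(\tau)((s)).$$
For $\partial=d/d\tau$ we have $\partial\phi_j(g)=s\,\phi_j(Dg)$. We now bound the number of poles of $\phi_j(f)$ independently of $j$.

\step2 Apply Section 3 to a differentially closed field $\kappa\supset\kappa_0(\tau)$. The $\phi_j$ define an embedding $\phi\colon K\to\Frac\sO$. The differential field $\phi(K)(s)$ has finite transcendence degree, so its elements are differentially algebraic over $\Q$.

Let $R=k[f_1,\dots,f_r]$, with $f_1=f$, be the ring of an affine open subset of $\Xb_k\setminus\Sigma$. Choose a monomial $b\in\sO$ with $b\phi(f_i)\in\sO$ for all $i$. The ring $k[s]$, with the derivation $sD$ and the maps $\phi_j$, is a chart. By Proposition \ref{chart}, it has an extension $A$ whose image contains $b$ and the $b\phi(f_i)$. The kernel of $A\to\sO$ is finitely generated, so we may assume that $A\subset\sO$. Then $\phi(R)\subset A[1/b]$. For all $j$ in some member $J$ of the ultrafilter, $\psi_j$ extends to $A[1/b]$ and $\psi_j\circ\phi=\phi_j$ on $R$.

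Let $H\in\sH_{T(f)}(n,q)\subset R$, and let $\delta(H)\ge0$ be its largest pole order along $\Sigma$. Since $\partial b=0$, we have $s^n\phi(a_n)=\partial^n\phi(f)/n!\in b^{-1}A$. Hence
\begin{equation}\label{away}
b^q\phi(H)\in A[1/s].
\end{equation}
The integral closure of $A$ is a Krull domain, by the Mori--Nagata theorem. Only finitely many of its height one valuations $v$ are positive on $s$. Each of them is trivial on $k$, and so has a center on $\Xb_k$. There is therefore an integer $C>0$, independent of $H$, such that $v(\phi(H))\ge-C\delta(H)v(s)$ for all these $v$. Together with \eqref{away}, this shows that $s^{C\delta(H)}b^q\phi(H)$ is integral over $A$. Applying $\psi_j$, we obtain
\begin{equation}\label{key}
\ord_s\phi_j(H)\ge-C\delta(H)-q\ord_s\psi_j(b)\qquad\text{for all $H$ and all } j\in J.
\end{equation}
The point is that $C$ does not depend on $j$.

\step3 By Lemma \ref{poles}, we may fix $q$ such that $\delta(H)\le nq/(2C)$ for all $n\ge q$ and $H\in\sH_{T(f)}(n,q)$. For $j\in J$, consider the expansion of $\phi_j(f)$ at the generic point of the unit disc:
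$$G(\sigma)=\phi_j(f)(\tau+\sigma)=\sum_ns^n\phi_j(a_n)\,\sigma^n\in\Lambda'[[\sigma]].$$
Its coefficients are bounded. By \eqref{key}, the elements of $\sH_G(n,q)$ have order at least $nq/2-O(1)$ as $n\to\infty$. Lemma \ref{hadamard} gives $0\ne Q'\in\Lambda'[\sigma]$ of degree less than $q$ with $Q'G\in\Lambda'\langle\sigma\rangle$.

Write $\phi_j(f)=N/Q$ in lowest terms in the principal ideal domain $\Lambda\langle\tau\rangle$, where $Q$ is a monic polynomial with integral coefficients. A B\'ezout relation between $N$ and $Q$ shows that $Q(\tau+\sigma)$ divides $Q'$ in $\Lambda'\langle\sigma\rangle$. Reducing modulo $s$ gives $\deg Q<q$. The same argument applies to $1/f$. So there is a $q$ such that, for infinitely many $j$,
$$\phi_j(f)=U_jP_j/Q_j,$$
where $U_j$ is a unit of $\Lambda\langle\tau\rangle$, and $P_j$, $Q_j$ are coprime polynomials of degree less than $q$ with constant term $1$ and with roots in the closed unit disc.

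Normalize the absolute value by $|z|=1/2$, so that $|s|=2^{-1/j}$. Let $0<\rho\le1$ be such that $T(f)$ and $T(1/f)$ converge for $|\tau|<\rho$. The roots of $P_j$ and $Q_j$ have absolute value at least $\rho$. Hence $\|P_j\|,\|Q_j\|\le\rho^{-q}$, while $\|U_j\|=|f|$.

Let $V\subset K$ be a $k$-subspace whose elements have absolute value at most $\lambda$. Let $\alpha,\beta\in V\otimes_kk[[\tau]]$, and let $g\tau^n$ be the first non-zero term of $\alpha+\beta T(f)$. Substituting $s\tau$ for $\tau$ and multiplying by $Q_j$, we get $|g||s|^n\le\lambda\rho^{-q}\max(1,|f|)$. Letting $j\to\infty$ gives
\begin{equation}\label{lead}
|g|\le\lambda\rho^{-q}\max(1,|f|).
\end{equation}

\step4 Let $\Theta$ be an ample divisor on $\Xb_k$. Set $V_d=H^0(\Xb_k,\sO(d\Theta))$ and
$$W_d=MV_d+MV_d\,T(f)\subset K((\tau)).$$
The first non-zero coefficients of the elements of $W_d$ form, together with $0$, a $k$-vector space. By \eqref{lead}, it is contained in $H^0(\Xb_k,\sO(d\Theta+c\Sigma))$ for some $c$ independent of $d$. Elements of $W_d$ whose first coefficients form a basis of this space span $W_d$ over $M$, by successive approximation. Thus
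$$\dim_MW_d\le h^0(d\Theta+c\Sigma)<2h^0(d\Theta)$$
for large $d$. The sum defining $W_d$ is therefore not direct, and $T(f)\in KM$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The passage from rational dependence on the initial conditions to algebraic groups goes back to Painlev\'e; see \cite{buium}, \cite{nishioka} and \cite{umemura}. We give the argument in order to keep track of the $p$-curvatures.

\begin{proof}[Proof of Theorem \ref{main} \textup{(1)}]
Let $D$ act on $K((\tau))$ coefficientwise. The derivation $D-\partial_\tau$ preserves $M$, agrees with $D$ on $K$, and kills $T(K)$. The involution $\sum g_n\tau^n\mapsto\sum T(g_n)(-\tau)^n$ preserves $M$ and exchanges $K$ with $T(K)$. By Proposition \ref{rational}, it follows that $K_M=KM=T(K)M$. So $K_M$ is generated over $M$ by finitely many constants.

Write these constants in terms of generators of $K$, and conversely. After expansion in a $k$-basis of $K$, the resulting identities amount to finitely many differential equations and inequations over $k$, satisfied by finitely many elements of $M$. They also have a solution in the differential closure $\Omega$ of $k$, whose field of constants is $\Qb$. Hence $K_\Omega$ is generated over $\Omega$ by constants. Since constants are linearly disjoint from $\Omega$ over $\Qb$, we have $K_\Omega=\Omega(Y)$ for a variety $Y$ over $\Qb$, with $D=0$ on $\Qb(Y)$. Let $\Phi\colon Y_\Omega\dashrightarrow X\times_B\operatorname{Spec}\Omega$ be the corresponding birational map.

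For general $y\in Y(\Qb)$, the point $\Phi(y)$ is a solution of $L$ in $\Omega$. Let $E$ be the differential field generated over $k$ by the coordinates of these solutions. An automorphism of $\Omega$ over $k$ fixes $\Phi$ if and only if it fixes $E$. So $E$ is the field of definition of $\Phi$. In particular, $K_E=E(Y)$, and finitely many solutions generate $E$. It is then the function field of an invariant subvariety of a power of $X$, so $D^p\equiv0$ on $E$.

Let $\sigma$ be a differential $k$-embedding of $E$ in a universal differential field with constants $\mathcal C$. The birational self-map $\Phi^{-1}\circ\sigma(\Phi)$ of $Y$ commutes with the derivation, and so is defined over $\mathcal C$. Hence $\sigma(E)\,\mathcal C=E\,\mathcal C$. Thus $E/k$ is strongly normal, and Lemma \ref{pv} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{(2)}]
We write $\sM(\cdot)$ for fields of meromorphic functions, and set $\sM=\sM(X_\Delta\times\DD)\subset\sM(X_\Delta)((\tau))$. We use induction on
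$$N=[\sM\cdot T(K):\sM].$$
Let $\sY\to X_\Delta\times\DD$ be the normal finite cover of degree $N$ with function field $\sM\cdot T(K)$, and let $\Phi\colon\sY\dashrightarrow\Xb$ be the flow. Shrinking $\Delta$ or $\DD$, or making a finite base change, does not increase $N$.

We will use the following observation. Let $Z\dashrightarrow X$ be dominant and generically finite, and suppose that the general fibers of $Z$ over $B$ are irreducible. Then an element of $\sM(X_\Delta)((\tau))$ has the same degree over $\sM(X_\Delta\times\DD)$ as over $\sM(Z_\Delta\times\DD)$, after shrinking $X$ and $Z$ so that the map is finite \'etale. Indeed, the fields $\sM(Z_\Delta\times\DD)$ and $\sM(Z_\Delta)((\tau))$ are then obtained from those of $X$ by applying $\otimes_{\C(X)}\C(Z)$. Shrinking $X$ does not change a finite degree, since it does not disconnect a normal cover.

\step1 We show that either (P) holds, or some model has a horizontal prime divisor $S$ that is not invariant under $L$ and along which $D$ has a pole.

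After shrinking $\Delta$ and $\DD$, we may assume that $t+\tau$ is non-constant on every ramification divisor of $\sY$. Suppose that none of these divisors projects to $X_\Delta$ with maximal rank. Then $\sY$ is unramified over $\{x\}\times\DD$ for almost every $x$, and (P) holds.

Otherwise, let $H$ be a ramification divisor that projects with maximal rank, and let $S\subset\Xb_\C$ be the Zariski closure of $\Phi(H)$. It dominates $B$. On any model, $D$ is not regular at the generic point of $S$, since otherwise the solutions would be single-valued near $H$. In particular $S\ne\Xb_\C$.

We now use Zariski's argument. If $S$ has codimension at least $2$, then blowing it up lowers the order along $H$ of the pull-back of a local volume form. So after finitely many blow-ups $S$ is a divisor. The foliation is regular at its general point, and the solutions $\Phi(x,\cdot)$ meet $S$ without being contained in it. Hence $S$ is not invariant. Spreading out and specializing, we obtain such a divisor over $\Qb$.

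By part (1), we may assume from now on that $S$ exists.

\step2 Let $o\in S(\Qb)$ be a general point over $\Delta$, and let $z$ be a local equation of $S$. The vector field $\xi=D/Dz$ is regular at $o$, and $\xi^p\equiv0$. Its flow gives local analytic coordinates $(u,\zeta)$ with $u\in S$, $\zeta=z$ and $\xi=\partial_\zeta$. Since $\xi t=1/Dz$ vanishes on $S$,
$$t=t_0(u)+t_e(u)\zeta^e+\cdots,\qquad e\ge2,\quad t_e(o)\ne0 .$$
Let $\omega$ be a primitive $e$-th root of unity. The implicit function theorem gives a germ $\sigma(u,\zeta)=(u,\omega\zeta+\cdots)$ with $t\circ\sigma=t$. It commutes with $D$. Continuation around the nearby branch point in $\DD$ transforms $T(f)(x,\cdot)$ into $T(f)(\sigma x,\cdot)$. Hence $T(f)\mapsto T(\sigma^*f)$ preserves all algebraic relations over $\sM$. Setting $\tau=0$, we see that $\sigma^*f$ is algebraic over $\sM(X_\Delta)$.

We claim that $g=\sigma^*f$ is algebraic over $K$ for every $f\in K$ regular at $o$. Suppose not, and let $x_0,\dots,x_m$ be a transcendence basis of $K$ regular at $o$. By Lemma \ref{flow}, the series $x_0,\dots,x_m,g$ in $(u,\zeta)$ are $A$-analytic. In each of them, the coefficient of $\zeta^i$ is a rational function on $S$ whose poles are bounded by $i+1$ times a fixed divisor.

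Let $d$ be large, and let $n=\lfloor c\,d^{(m+2)/(m+1)}\rfloor$ with $c>0$ small. We look for a polynomial $P_d\ne0$ over $\mathbb Z$, of degree less than $d$ in each of $m+2$ variables, such that $h_d=P_d(x_0,\dots,x_m,g)$ is divisible by $\zeta^n$. By B\'ezout's theorem, it suffices that each of the first $n$ coefficients vanish at $o$ to an order $O(n)$. These are $O(n^{m+1})$ linear equations of logarithmic height $O(n)$ in $d^{m+2}$ unknowns. Siegel's lemma gives a solution with coefficients bounded by $\exp O(n)$. By assumption $h_d\ne0$. Let $\ell_d(u)\zeta^{w_d}$ be its first term. Then $w_d\ge n$, $d=o(w_d)$, and the $\ell_d$ satisfy the hypotheses of Lemma \ref{liouville}.

For almost every $y\in S(\C)$ near $o$, take a general algebraic curve through $y$ in the fiber of $\Xb$ containing $y$. It is transverse to $S$. The restriction of $g$ to this curve extends meromorphically to a finite branched cover of a Zariski open subset. After filling in $y$, this cover is a parabolic Riemann surface. So, for any $\gamma>0$, it has a relatively compact domain whose Green function with pole $y$ is at least $\gamma-\log|z|$ near $y$. The Poisson--Jensen formula on this domain gives
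$$\log|\ell_d(y)|\le O(n)+C_{y,\gamma}\,d-\gamma w_d,$$
where the first term does not depend on $\gamma$. Thus $w_d^{-1}\log|\ell_d(y)|\to-\infty$. This contradicts Lemma \ref{liouville} and proves the claim.

\step3 The field $K\cdot\sigma^*K$ is the function field of a variety $Z$ with two generically finite maps $p_1,p_2$ to $X$ over $B$. Its elements that are algebraic over $k$ are germs of functions of $t$ alone, and so are fixed by $\sigma$. After adjoining them to $k$, we may assume that the general fibers of $Z$ over $B$ are irreducible.

Let $f\in K$, and let $\mathcal P$ be the minimal polynomial of $T(f)$ over $\sM$. By the observation above, $p_1^*\mathcal P$ and $p_2^*\mathcal P$ are irreducible. They have the common root $T(\sigma^*f)$, so they are equal. Consider the equivalence relation on $X$ generated by $Z$. If $x\in X_\Delta$ is very general and $x'$ is equivalent to $x$, then $T(f)(x',\cdot)$ is a root of $\mathcal P(x,\cdot)$. So $f$ takes at most $N$ values on the class of $x$. The classes thus have bounded size, and the relation is algebraic and generically finite.

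The differential field $K'=\{f\in K:\sigma^*f=f\}$ contains $k$, and it contains the symmetric functions of the values of any $f\in K$ on the classes. Hence $K/K'$ is finite. The $\sM$-embeddings of $\sM\cdot T(K)$ given by $T(f)\mapsto T(f)$ and by $T(f)\mapsto T(\sigma^*f)$ are distinct, and they agree on $T(K')$. So $[\sM\cdot T(K'):\sM]<N$. By the observation, applied to $K/K'$, the field $K'$ satisfies (A) with a smaller value of $N$. Also $D^p\equiv0$ on $K'$. By induction $K'_E$, and therefore $K_E$, contains $m$ independent first integrals for a field $E$ as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $L$ has algebraic leaves, then it is closed under $p$-th powers for almost all $p$. Moreover each $T(f)$ is algebraic over $K(\tau)$, so (A) holds. Conversely, the Grothendieck--Katz conjecture implies that the field $E$ of Theorem \ref{main} is finite over $k$. Then a finite extension of $K$ contains $m$ independent first integrals.
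\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $B\subset S$ be a general affine curve over $\Qb$ such that $\pi_1(B)\to\pi_1(S)$ is surjective. The foliation induced on an affine open subset $X$ of $V\times_SB$ satisfies (P). Let $E$ and $\Phi$ be as in the proof of Theorem \ref{main} (1), and let $G$ be the Galois group of $E/k$. We first show that $E/k$ is finite. In case (1) this is Lemma \ref{pv}.

The field $E$ is generated by solutions of $L$, so the monodromy group of the linear system is a quotient of $\Gamma$. In case (2), it is virtually solvable by the Tits alternative. Vanishing of almost all $p$-curvatures implies that the singularities are regular \cite[Theorem 13.0]{katz}, so this group is Zariski dense in $G$. Lemma \ref{pv} applies again.

The linear group $G^0$ is a rational variety. If it is non-trivial, then by Fact \ref{kolchin}, $\Phi$ gives a dominant rational map from $(Y\times G^0)_{\bar k}$ to the geometric generic fiber of $X\to B$ that is not constant in the second variable. This fiber is then uniruled, which is excluded in case (3).

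So $E/k$ is finite. A subgroup of finite index of $\Gamma$ then preserves first integrals that generically separate the points of a fiber. Hence $\Gamma$ is finite. For a suitable finite \'etale cover $S'$ of $S$ and a point $s\in S(\Qb)$, parallel transport is therefore a holomorphic map $V_s\times S'\to V$. Near a $\Qb$-point over $s$ it is a composition of the flows of the horizontal lifts of coordinate vector fields, so its graph is $A$-analytic by Lemma \ref{flow}. The graph is parametrized by a quasi-projective variety, and thus has the Liouville property. An $A$-analytic germ with the Liouville property is algebraic \cite[Theorem 3.4]{bost}, and so the leaves of $F$ are algebraic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{andre} Y. Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.
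\bibitem{adh} M. Aschenbrenner, L. van den Dries and J. van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Ann. of Math. Studies 195, 2017.
\bibitem{bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.
\bibitem{bcl} J.-B. Bost and A. Chambert-Loir, \emph{Analytic curves in algebraic varieties over number fields}, Algebra, arithmetic, and geometry I, Progr. Math. 269, 2009, 69--124.
\bibitem{buium} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, 1986.
\bibitem{druel} S. Druel, \emph{$A$-analyticity of separatricies of foliations}, arXiv preprint, 2024.
\bibitem{esbt} T. Ekedahl, N. Shepherd-Barron and R. Taylor, \emph{A conjecture on the existence of compact leaves of algebraic foliations}, preprint, 1999.
\bibitem{hadamard} J. Hadamard, \emph{Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor}, J. Math. Pures Appl. 8 (1892), 101--186.
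\bibitem{katz} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.
\bibitem{kolchin} E. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.
\bibitem{ll} Y. H. J. Lam and D. Litt, \emph{$p$-curvature and non-abelian cohomology}, arXiv:2601.07933.
\bibitem{liu1} Y. Liu, \emph{Holonomy and integrability of $p$-closed foliations}, arXiv:2608.26813.
\bibitem{liu2} Y. Liu, \emph{Algebraic integrability of $p$-closed corank one foliations}, arXiv:2611.39254.
\bibitem{nishioka} K. Nishioka, \emph{Differential algebraic function fields depending rationally on arbitrary constants}, Nagoya Math. J. 113 (1989), 173--179.
\bibitem{pc} N. Pynn-Coates, \emph{Differential-henselianity and maximality of asymptotic valued differential fields}, arXiv:1805.05890.
\bibitem{umemura} H. Umemura, \emph{Second proof of the irreducibility of the first differential equation of Painlev\'e}, Nagoya Math. J. 117 (1990), 125--171.
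\end{thebibliography}

\end{document}
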